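\documentclass[11pt,a4paper,leqno]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dettwo}{\operatorname{det}_2}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
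\title{Exact asymptotics of the hard-wall probability\\[2pt] for the Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute, up to a factor $1+o(1)$, the probability of the hard-wall event $\{\varphi\ge-h\text{ on }ND\}$, where $\varphi$ is the Gaussian free field on $\Z^d$, $d\ge3$, and $D$ is a bounded Lipschitz domain. The result is uniform in $h\ge-N^c$. It thus includes the classical wall $h=0$, as well as the critical window in which Li and Shi recently found the leading order of the logarithm. The formula involves a convex variational problem, a regularized determinant and Gaussian integrals of bounded dimension, and its relative error can be made smaller than any given power of $N$. In the critical window, the first correction to the variational cost has order $N^{d-4/(1+\alpha)}$ times an explicit power of $\log N$, where $\alpha$ is the return probability of simple random walk. For $d=3$ we express the probability in the window through continuum quantities, with a Fredholm determinant as the constant prefactor.
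\end{abstract}

\setcounter{section}{-1}
\section{Introduction and main results}

Consider the Gaussian free field $\varphi$ on $\Z^d$, $d\ge3$, and the event that $\varphi\ge-h$ at all lattice points of a dilated domain $ND$. Li and Shi \cite{LS} showed that the cost of this event changes its nature in a narrow window of levels around $\sqrt{4g_0\log N}$, where $g_0=\E\varphi_0^2$. Inside the window they determined the logarithm of the probability with an error $o(N^{d-2}/\log N)$. The purpose of this article is to determine the probability itself.

Our main result, Theorem~\ref{thm:main}, replaces that error by $O(N^{-M})$, for any prescribed $M$. It holds in every dimension $d\ge3$, with a single formula inside the window and on both sides of it. Theorem~\ref{thm:size} bounds the terms of the formula and shows that in dimensions three and four only sets of at most two sites are needed. Theorem~\ref{thm:window} evaluates the terms in the critical window.

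\paragraph{Background.}
For $h=0$, Bolthausen, Deuschel and Zeitouni \cite{BDZ} found the leading order $N^{d-2}\log N$ of the logarithm of the probability, with its capacitary constant. Deuschel and Giacomin \cite{DG} described the conditioned field. Feldheim, Feldheim and Muirhead \cite{FFM} extended the leading-order asymptotics to stationary fields with a spectral singularity and to moving levels. Besides the window, \cite{LS} treats a range of levels on each side of it, again to leading logarithmic order. At the much lower wall $h\approx\sqrt{2dg_0\log N}$ the event is no longer rare, and its probability is given by the Gumbel law of Chiarini, Cipriani and Hazra \cite{CCH}. Estimates beyond the leading order are available for the planar field \cite{FLW} and on the tree \cite{FHL}. We are not aware of earlier asymptotics up to a factor $1+o(1)$ in the large-deviation regime on $\Z^d$, $d\ge3$.

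The shape of our formula is modelled on the theory of Coulomb gases, where one expands around a screened Gaussian theory. See Meeron \cite{Meeron} and Abe \cite{Abe} for the formal expansions, and Brydges and Federbush \cite{BF} and Kennedy \cite{Kennedy} for rigorous results.

\subsection{Setting and the expansion}

Let $P$ be the transition operator of simple random walk, $g=(I-P)^{-1}$ its Green function, $g_0=g(0,0)$, and $\cE(u,u)=\langle u,(I-P)u\rangle$. Under $\Pp$, the field $\varphi$ is centered Gaussian with covariance $g$. As in \cite{LS}, $D$ is the closure of a nonempty bounded Lipschitz domain and $D_N=(ND)\cap\Z^d$. For a finite set $A\subset\Z^d$ and a wall $h:A\to\R$ put
\[
 \Omega=\{\varphi_x\ge-h_x\text{ for all }x\in A\}.
\]
The main example is $A=D_N$ with $h$ constant.

Let $p(t)=\Pp(\varphi_0<-t)$ and $w=-\log(1-p)$. The function $w$ is positive, decreasing and convex. The lattice counterpart of the variational problem of \cite{LS} is
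\begin{equation}\label{eq:F}
 \cF=\min_u\Big\{\frac12\cE(u,u)+\sum_{x\in A}w(h_x+u_x)\Big\},
\end{equation}
where $u:\Z^d\to\R$ vanishes at infinity. From now on $u$ denotes the unique minimizer, and
\[
 b_x=h_x+u_x,\qquad \rho_x=-w'(b_x),\qquad V_x=w''(b_x)\qquad(x\in A).
\]
We set $\rho=V=0$ off $A$ and also regard $V$ as a diagonal matrix. For $a\in(0,1)$, we say that $(A,h)$ is \emph{dilute} with parameters $(a,N)$ if
\begin{equation}\label{eq:dilute}
 |A|\le N^{1/a},\qquad \min_{x\in A}b_x\ge\sqrt{2ag_0\log N}.
\end{equation}

\paragraph{Heuristics.}
After the shift by $u$, the wall at $x$ lies at distance $b_x$. On a slowly varying displacement $t$ it acts like the potential $w(b_x+t)$. The linear part of this potential is balanced by the choice of $u$. Its quadratic part gives the field a mass $V_x$, and so produces a determinant. What remains should come from small groups of sites.

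\medskip
To describe the remainder, let $\Q$ be the law of the centered Gaussian field with covariance $g_V=(I-P+V)^{-1}$, and set
\begin{equation}\label{eq:Y}
 Y_x=\one_{\{\varphi_x\ge-b_x\}}e^{q_x},\qquad
 q_x=w(b_x)-\rho_x\varphi_x+\tfrac12V_x(\varphi_x^2-g_0).
\end{equation}
For $J,K\subset A$ define
\begin{equation}\label{eq:U}
 \Phi(J)=\log\E^{\Q}\prod_{x\in J}Y_x,\qquad
 U(K)=\sum_{J\subset K}(-1)^{|K\setminus J|}\Phi(J).
\end{equation}
Thus $U(K)$ is an explicit function of Gaussian integrals of dimension at most $|K|$. For an operator $\mathsf K$ with eigenvalues $\lambda_i$, write $\dettwo(I+\mathsf K)=\prod_i(1+\lambda_i)e^{-\lambda_i}$.

\begin{theorem}[Exact asymptotics]\label{thm:main}
Let $d\ge3$. There is $c_D>0$ with the following property. For every $M$ there is $k_0$, independent of $N$ and $h$, such that for each fixed $k\ge k_0$,
\begin{equation}\label{eq:main}
 \Pp(\Omega)=\dettwo(I+gV)^{-1/2}
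 \exp\Big\{-\cF+\sum_{K\subset A,\ |K|\le k}U(K)+O(N^{-M})\Big\}
\end{equation}
for $A=D_N$, uniformly over constant walls $h\ge-N^{c_D}$. If $D$ is a union of closed balls of a fixed radius, any $c_D<1$ is allowed.

More generally, for each $a\in(0,1)$, \eqref{eq:main} holds uniformly over all pairs $(A,h)$ satisfying \eqref{eq:dilute}, with $k_0=k_0(d,a,M)$.
\end{theorem}

If the sum runs over all subsets of $A$, then \eqref{eq:main} is an identity without error term. The content of the theorem is that the sum may be stopped at a size that does not grow with $N$.

\subsection{The corrections and the critical window}

Let $\alpha=1-1/g_0$ be the return probability of the walk, which is also the correlation of neighbouring values of $\varphi$. Put
\[
 \gamma_m=d-\frac{2(m+1)}{1+m\alpha},\qquad
 p_2(t)=\Pp(\varphi_0<-t,\ \varphi_{e_1}<-t).
\]
It is known that $\alpha=0.34053\ldots$ for $d=3$ and $\alpha=0.19320\ldots$ for $d=4$ \cite[Section~5.9]{Finch}. Hence $(\gamma_1,\gamma_2)\approx(0.016,-0.569)$ for $d=3$ and $(\gamma_1,\gamma_2)\approx(0.648,-0.328)$ for $d=4$.

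\begin{theorem}[Size of the corrections]\label{thm:size}
Let $A=D_N$ and fix a sequence $H_N=N^{o(1)}$. The following hold uniformly over constant $h\ge-H_N$.
\begin{enumerate}[label=(\roman*)]
\item For every fixed $k\ge2$, \eqref{eq:main} holds with $O(N^{-M})$ replaced by $O(N^{\gamma_m+o(1)})$, where $m=\lceil k/3\rceil+1$. In particular, for $d=3,4$ the choice $k=2$ gives $\Pp(\Omega)$ up to a factor $1+o(1)$.
\item There is $\gamma'=\gamma'(d)<\gamma_1$ such that
\begin{equation}\label{eq:pairs}
 \Pp(\Omega)=\dettwo(I+gV)^{-1/2}
 \exp\Big\{-\cF+d\sum_{x\in D_N}p_2(b_x)+O(N^{\gamma'})\Big\}.
\end{equation}
For $d=3$ one can take $\gamma'=-1/6$.
\end{enumerate}
\end{theorem}

The critical window of \cite{LS} consists of the levels
\begin{equation}\label{eq:window}
 h=\sqrt{g_0(4\log N+\log\log N+2\beta_N)},\qquad\beta_N\to\beta\in\R.
\end{equation}
Theorem~0.1 of that article states that $-\log\Pp(\Omega)\sim\mathcal C(\beta)N^{d-2}/\log N$, where
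\[
 \mathcal C(\beta)=\min_{f\in D^1(\R^d)}\Big\{\frac{g_0}{16d}\int_{\R^d}|\nabla f|^2\dd x
 +\frac1{2\sqrt{2\pi}}\int_De^{-\beta-f}\dd x\Big\}
\]
and $D^1(\R^d)$ is the homogeneous Sobolev space. By \cite[Proposition~0.2]{LS}, the minimizer $f_\beta$ is unique, bounded and continuous, and
\begin{equation}\label{eq:fbeta}
 f_\beta=G*\mathsf V_\beta,\qquad
 \mathsf V_\beta=\frac{4d}{\sqrt{2\pi}\,g_0}e^{-\beta-f_\beta}\one_D,
\end{equation}
where $G$ is the fundamental solution of $-\Delta$.

\begin{theorem}[Critical window]\label{thm:window}
Let $A=D_N$ and let $h$ be as in \eqref{eq:window}.
\begin{enumerate}[label=(\roman*)]
\item For every $d\ge3$ we have $\cF\sim\mathcal C(\beta)N^{d-2}/\log N$, and
\[
 \log\Pp(\Omega)+\cF\sim
 \frac{d(1+\alpha)^{3/2}}{8\pi(1-\alpha)^{1/2}}\,
 \frac{N^{d-4/(1+\alpha)}}{(\log N)^{(2+\alpha)/(1+\alpha)}}
 \int_De^{-2(\beta+f_\beta)/(1+\alpha)}\dd x .
\]
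\item Let $d=3$, and let $v_N$ attain the minimum
\[
 \overline{\cF}_N=\min_{v\in D^1(\R^3)}
 \Big\{\frac N{12}\int_{\R^3}|\nabla v|^2\dd x+N^3\int_Dw(h+v)\dd x\Big\}.
\]
Let $\mathsf K_\beta$ be the Hilbert--Schmidt operator with kernel $\sqrt{\mathsf V_\beta(x)\mathsf V_\beta(y)}/(4\pi|x-y|)$. Then
\[
 \Pp(\Omega)=\frac{1+o(1)}{\sqrt{\dettwo(I+\mathsf K_\beta)}}\,
 \exp\Big\{-\overline{\cF}_N+3N^3\int_Dp_2(h+v_N)\dd x\Big\}.
\]
\end{enumerate}
\end{theorem}

Part (i) contains \cite[Theorem~0.1]{LS} and gives the exact accuracy of the variational approximation. In dimension three the contribution of neighbouring pairs diverges, but only just, because $\alpha$ slightly exceeds $1/3$.

\paragraph{Strategy of the proofs.}
We never estimate $U(K)$ for large sets $K$. Instead we view $\Phi$ as a function on the cube $\{0,1\}^A$ and show that, for every $M$, it lies within $N^{-M}$ of some polynomial of bounded degree. The symmetrization device of Minsky and Papert \cite{MP}, familiar from the study of approximate degree \cite{NS}, then forces \eqref{eq:main}. The approximating polynomials need not be identified, so we are free to construct them with auxiliary scales.

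As is customary for Coulomb systems \cite{BF}, we split the field into a short-range and a long-range part. The first is integrated by a polymer expansion, and leaves a convex effective potential for the second. The Brascamp--Lieb inequality confines the long-range part to a small cube. There each Gaussian integration by parts gains a power of $N$, in the spirit of the Schwinger--Dyson method for matrix models \cite{BG}. Once Theorem~\ref{thm:main} is known, finitely many orders remain, and these are bounded by power counting.

\subsection{Discussion and open problems}
\begin{enumerate}[label=(\arabic*)]
\item \emph{Higher walls.} For a smooth domain and $-h$ of order $N$, we expect the field to stay within distance of order one from the wall along the boundary. Then \eqref{eq:dilute} fails, and our method gives nothing.
\item \emph{The order of truncation.} We do not claim that the exponents in Theorem~\ref{thm:size}(i) are optimal. What is the least $k$ that gives a factor $1+o(1)$ when $d\ge5$?
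\end{enumerate}

\subsection{Organization}
Section~\ref{sec:prelim} contains the tools and the estimates on $u$. Sections~\ref{sec:short} and~\ref{sec:long} treat the two parts of the field. Theorems~\ref{thm:main}, \ref{thm:size} and~\ref{thm:window} are proved in Sections~\ref{sec:proof}, \ref{sec:size} and~\ref{sec:window} respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Green bounds}

Constants may depend on $d$, $D$, $a$ and on orders and precisions that have been fixed, but never on $N$, $A$ or $h$. We always assume that $N$ is large. A quantity is \emph{negligible} if it is $O(N^{-M})$ for every $M$. Kernels such as $g$ and $g_V$ are identified with their restrictions to $A\times A$, and $\|\cdot\|_\infty$ is the supremum norm on $\R^A$ or the associated operator norm. With $\phi_s$ the centered normal density of variance $s$,
\begin{equation}\label{eq:w}
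 -w'(t)=\frac{\phi_{g_0}(t)}{1-p(t)},\qquad w''(t)=-\frac t{g_0}w'(t)+w'(t)^2 .
\end{equation}

For $x\ne y$ we have $g(x,y)\le\alpha g_0$ and, by \cite[Theorem~4.3.1]{LL},
\begin{equation}\label{eq:green}
 g(x,y)=2d\,G(x-y)+O(|x-y|^{-d}).
\end{equation}
Let $V'\ge0$ be supported on $A$. Then $g_{V'}=(I-P+V')^{-1}$ is the Green function of the walk that is killed with probability $V'_y/(1+V'_y)$ at each visit to $y$, where only visits that it survives are counted. Thus $0\le g_{V'}\le g$, both entrywise and as quadratic forms, and $g=g_{V'}+gV'g_{V'}$. Since the total probability of being killed is at most one,
\begin{equation}\label{eq:killing}
 \sum_yg_{V'}(x,y)V'_y\le1,\qquad
 \|(I+gV')^{-1}\|_\infty=\|I-g_{V'}V'\|_\infty\le2 .
\end{equation}

For finite $K$ let $\kappa(K)=g_0\operatorname{cap}(K)$, where $\operatorname{cap}$ is the lattice capacity. The function $\kappa$ is monotone and subadditive, and equals one on singletons. Testing the variational formula for capacity with the uniform measure gives
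\begin{equation}\label{eq:kappa}
 \kappa(K)\ge\frac{g_0|K|^2}{\sum_{x,y\in K}g(x,y)}
 \ge\max\Big\{c|K|^{1-2/d},\ \frac{|K|}{1+(|K|-1)\alpha}\Big\}.
\end{equation}

\subsection{Gaussian tools and polymers}

Let $\zeta$ be centered Gaussian with covariance at most $g$ as a quadratic form. Its integral against the equilibrium measure of $K$ has variance at most $\operatorname{cap}(K)$. Hence
\begin{equation}\label{eq:tail}
 \Pp(\zeta_x<-t\text{ for all }x\in K)\le e^{-t^2\kappa(K)/(2g_0)}\qquad(t\ge0).
\end{equation}

We use two facts from \cite{BL}. Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem). If a probability measure $\mu$ has a log-concave density with respect to a Gaussian measure of covariance $\Lambda$, then its covariance is at most $\Lambda$. Applying the second fact to the linear tilts of $\mu$ gives
\begin{equation}\label{eq:BL}
 \mu\big(|\psi_x-\mu(\psi_x)|>t\big)\le2e^{-t^2/(2\Lambda(x,x))}.
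\end{equation}

We also need the standard polymer expansion. Let $(X_B)$ be finitely many random variables indexed by points of $\Z^d$. Call two indices adjacent if their $\ell^\infty$ distance is at most one. Assume that two subfamilies are independent whenever no index of one is adjacent to an index of the other, and that $\|X_B\|_{L^{2^d}}\le\eta$. A \emph{polymer} is a connected set $\Pi$ of indices, and its activity is $z(\Pi)=\E\prod_{B\in\Pi}X_B$. H\"older's inequality over the $2^d$ parity classes gives $|z(\Pi)|\le\eta^{|\Pi|}$. For $\eta\le\eta_0(d)$, the theorem of Koteck\'y and Preiss (\cite{KP}; see also \cite[Theorem~5.4]{FV}) yields
\begin{equation}\label{eq:KP}
 \log\E\prod_B(1+X_B)=\sum_{l\ge1}\sum_{\Pi_1,\dots,\Pi_l}c(\Pi_1,\dots,\Pi_l)\,z(\Pi_1)\cdots z(\Pi_l).
\end{equation}
The coefficients do not depend on the activities, and they vanish unless $\bigcup_i\Pi_i$ is connected. For each $B$ and $n$, the terms with $B\in\bigcup_i\Pi_i$ and $\sum_i|\Pi_i|=n$ have total absolute value at most $(C\eta)^n$.

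\subsection{Tame functions}

We identify $J\subset A$ with its indicator $(j_x)\in\{0,1\}^A$. We shall consider families of functions $F$ on $\{0,1\}^A$, or on the product of $\{0,1\}^A$ and a cube in $\R^A$. They depend on $N$, on a dilute pair $(A,h)$, and possibly on further parameters. Write $\|F\|$ for the supremum norm, and $\dist_k(F)$ for the distance in this norm to the polynomials of total degree at most $k$.

A family is \emph{tame} if $\|F\|\le N^C$ and if for every $M$ there is $k$ with $\dist_k(F)=O(N^{-M})$, uniformly over the family. Tameness is preserved by products of boundedly many factors, and by linear combinations of $N^{O(1)}$ members with coefficients of size $N^{O(1)}$. As $\dist_k$ is a seminorm, it is also preserved by averaging over a parameter. A family that can be approximated to every precision $N^{-M}$ by a tame family is tame.

\begin{lemma}[Symmetrization]\label{lem:sym}
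Let $F:\{0,1\}^A\to\R$ be tame and put $\widehat F(K)=\sum_{J\subset K}(-1)^{|K\setminus J|}F(J)$. For every $M$ there is $k_0$ such that, for each fixed $k\ge k_0$,
\[
 F(A)=S_kF+O(N^{-M}),\qquad\text{where } S_kF=\sum_{|K|\le k}\widehat F(K).
\]
\end{lemma}

\begin{proof}
The numbers $\widehat F(K)$ are the coefficients of the multilinear polynomial representing $F$. For any function $F'$ we have $|S_kF'|\le(1+2|A|)^k\|F'\|$.

Suppose that $F'$ has degree at most $n$. For $t\in[0,1]$, the polynomial $\sum_Kt^{|K|}\widehat{F'}(K)$ is the mean of $F'$ under independent Bernoulli variables with parameter $t$. It has degree at most $n$ and is bounded by $\|F'\|$ on $[0,1]$, so its coefficients are at most $C_n\|F'\|$ in absolute value. Hence $|S_kF'|\le C_n\|F'\|$, with a constant independent of $|A|$.

Choose $k_0$ and a polynomial $F_1$ of degree at most $k_0$ with $\|F-F_1\|=O(N^{-M})$. Given $k\ge k_0$, choose a polynomial $F_2$ of bounded degree with $\|F-F_2\|=O(N^{-M-k/a})$. Since $S_kF_1=F_1(A)$,
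\[
 F(A)-S_kF=(F-F_1)(A)+S_k(F_1-F_2)+S_k(F_2-F).
\]
Each of the three terms is $O(N^{-M})$.
\end{proof}

\subsection{The optimal profile}

Among functions with given values on $A$, the energy is minimized by the harmonic extension. So \eqref{eq:F} is a finite-dimensional, strictly convex and coercive problem, and its minimizer solves $u=g\rho$. In particular $u\ge0$. The solution is stable: for every $v\in\R^A$,
\begin{equation}\label{eq:stable}
 \|u-v\|_\infty\le2\,\|v+g\,w'(h+v)\|_\infty .
\end{equation}
Indeed, by the mean value theorem the vector on the right equals $(I+gV')(v-u)$ for some $V'\ge0$, and \eqref{eq:killing} applies.

\begin{lemma}\label{lem:profile}
Let $A=D_N$, let $h$ be constant, and fix $\eps\in(0,1)$.
\begin{enumerate}[label=(\roman*)]
\item There is $c_\eps>0$ such that $\min_Ab\ge\sqrt{(4-\eps)g_0\log N}-1$ whenever $h\ge-N^{c_\eps}$.
\item If $D$ is a union of closed balls of a fixed radius and $h\ge-N^{1-\eps}$, then $\min_Ab\ge\sqrt{\eps g_0\log N}$.
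\item If $h\le\log N$, then $\max_Ab\le2\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $b_*=\sqrt{(4-\eps)g_0\log N}$ and $\ell=b_*-h$. Since $u\ge0$ we may assume $\ell>0$. With $\lambda=N^{-2+\eps/4}$ and $(X_n)$ the simple random walk, put
\[
 \sigma(x)=E_x\prod_{n\ge0}\big(1+\lambda\one_A(X_n)\big)^{-1},\qquad v=\ell(1-\sigma).
\]
Then $v$ vanishes at infinity, $h+v\le b_*$, and $(I-P)v=\ell\lambda\sigma\one_A$. As $-w'(b_*)=N^{-2+\eps/2+o(1)}$, for $c_\eps<\eps/4$ we get $(I-P)v\le-w'(h+v)\one_A$. Because $w'$ is increasing, $(v-u)_+$ is subharmonic, and therefore $u\ge v$.

Let $x\in A$ and $\lambda^{-1/2}\le R\le cN$. By the interior cone condition, $A$ contains a lattice ball of radius $cR$ within distance $R$ of $x$. A walk started within distance $R$ of $x$ thus has probability at least $c$ of spending $cR^2\ge c/\lambda$ steps in $A$ before reaching distance $2R$ from $x$. Using the strong Markov property at the scales $R=4^i\lambda^{-1/2}$, we obtain $\sigma(x)\le CN^{-c\eps}$. Hence $\ell\sigma\le1$ on $A$ if $c_\eps$ is small, which proves (i).

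(ii) Let $x$ minimize $u$ over $A$, and let $H$ be the first positive time at which the walk is in $A$. The point $x$ belongs to a lattice ball of radius $cN$ contained in $A$, and the escape probability from such a ball is at most $C/N$ \cite[Chapter~6]{LL}. Therefore
\[
 -w'(b_x)=\rho_x=u_x-E_x[u(X_H);H<\infty]\le u_xP_x(H=\infty)\le Cu_x/N .
\]
Either $b_x\ge\log N$ or $u_x\le2N^{1-\eps}$, and in the second case \eqref{eq:w} gives the claim.

(iii) The function $v=(h+u-\log N)_+$ vanishes at infinity and satisfies $(I-P)v\le|w'(\log N)|\one_A$. Hence $v\le CN^2|w'(\log N)|=o(1)$.
\end{proof}

\section{The short-range field}\label{sec:short}

In this section and the next, $(A,h)$ is any pair satisfying \eqref{eq:dilute}. By \eqref{eq:w},
\begin{equation}\label{eq:small}
 \rho_x\le V_x,\qquad b_x^2V_x\le N^{-a+o(1)}.
\end{equation}
For $J\subset A$ define log-concave weights and a partition function by
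\begin{equation}\label{eq:Z}
 \omega_x(t)=\begin{cases}\one_{\{t\ge-b_x\}}e^{-\rho_xt},&x\in J,\\
 e^{-V_xt^2/2},&x\in A\setminus J,\end{cases}
 \qquad Z(J)=\E\prod_{x\in A}\omega_x(\varphi_x).
\end{equation}
Our goal is to show that $\log Z$ is tame. All estimates will be uniform in $J$.

\subsection{Scales and the effective potential}

Set
\[
 \tau=\frac1{8g_0},\qquad\delta=\frac{\tau^2a}{2^{d+1}d},\qquad T=\lfloor N^\delta\rfloor .
\]
The operator $\widetilde P=(I+P)/2$ is positive semidefinite, and
\[
 g=\Gamma+\Lambda,\qquad\Gamma=\frac12\sum_{0\le n<T}\widetilde P^n,\qquad
 \Lambda=\frac12\sum_{n\ge T}\widetilde P^n .
\]
Both kernels have almost everywhere positive Fourier transforms, so they are positive definite on $A$. Write $\varphi=\zeta+\psi$ with independent fields of covariances $\Gamma$ and $\Lambda$, and let $\Gamma_0,\Lambda_0$ be their variances. The kernel $\Gamma$ is nonnegative and vanishes at $\ell^\infty$ distance $T$ or more. Moreover $\Gamma-\frac12I$ is positive semidefinite. It follows that
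\begin{equation}\label{eq:Gamma}
 \|\Gamma\|_\infty\le T/2,\qquad 0\le\Gamma(x,y)/\Gamma_0\le1-4\tau\quad(x\ne y).
\end{equation}
The small parameter of the argument is
\[
 r=\Lambda_0^{1/3}\asymp T^{-(d-2)/6}.
\]
It is of the order of a negative power of $N$, and $r^2\ge T^{-d}$.

For deterministic $\psi\in\R^A$ define the effective potential
\[
 W(J,\psi)=-\log\E\prod_{x\in A}\omega_x(\zeta_x+\psi_x).
\]
It is smooth in $\psi$, and convex by Pr\'ekopa's theorem. Writing out the Gaussian density shows that $\frac12\langle\psi,\Gamma^{-1}\psi\rangle-W$ is the logarithm of a Laplace transform, hence also convex. Thus
\begin{equation}\label{eq:hess}
 0\le\nabla^2W\le\Gamma^{-1}\le2I .
\end{equation}

Partition $\Z^d$ into cubes of side $2T$, and call their nonempty intersections with $A$ \emph{blocks}.

\begin{lemma}\label{lem:block}
Let $B$ be a subset of a block. Let $(t_y)_{y\in B}$ be Gaussian variables with variances at most $g_0$ and $|\E t_y|\le(1-\tau)b_y$. Then $X_B=\prod_{y\in B}\omega_y(t_y)-1$ satisfies $\|X_B\|_{L^{2^d}}\le r^2$.
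\end{lemma}

\begin{proof}
With $\Theta=\sum_{y\in B}(\rho_y|t_y|+V_yt_y^2)$ we have
\[
 |X_B|\le\one_{\{t_y<-b_y\text{ for some }y\in B\}}+\Theta e^\Theta .
\]
The event has probability at most $CT^dN^{-\tau^2a}$. By \eqref{eq:small} and H\"older's inequality, each fixed moment of $e^\Theta$ is bounded, and each fixed $L^s$ norm of $\Theta$ is at most $T^dN^{-a+o(1)}$. Since $N^{\tau^2a}\ge T^{2^{d+1}d}$, the norm of $X_B$ is $o(T^{-d})$.
\end{proof}

\subsection{Polynomial approximation}

\begin{proposition}\label{prop:Wtame}
The functions $W$ and $\partial_xW=\partial W/\partial\psi_x$, $x\in A$, are tame on $\{0,1\}^A\times[-r,r]^A$.
\end{proposition}

\begin{proof}
By \eqref{eq:hess}, $\partial_xW$ is within $N^{-M}$ of a difference quotient of $W$ with step $N^{-M}$. So it is enough to show that $W$ is tame for $\psi\in[-2r,2r]^A$.

\smallskip\noindent\emph{Reduction to boundedly many blocks.}
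Put $t_x=\zeta_x+\psi_x$. Lemma~\ref{lem:block} allows us to apply \eqref{eq:KP} with $\eta=r^2$. This gives $|W|\le C|A|$. Keeping only the terms of total size at most $n_0$ causes an error at most $|A|(Cr^2)^{n_0}$, and leaves $O(|A|)$ products of boundedly many activities. Each activity is a signed sum of boundedly many expressions
\[
 \E\prod_{x\in S}\omega_x(t_x),
\]
where $S$ is a union of at most $n_0$ blocks. In particular $|S|\le N^{a/16}$. It remains to prove that these expressions are tame.

\smallskip\noindent\emph{Reduction to boundedly many sites.}
Let $\xi_x=\one_{\{t_x<-b_x\}}$, and write $\xi_K$ and $j_K$ for products over $x\in K$. Then
\[
 \prod_{x\in S}\omega_x(t_x)=e^{-L}\prod_{x\in S}(1-j_x\xi_x),\qquad
 L=\sum_{x\in S}\big(j_x\rho_xt_x+\tfrac12(1-j_x)V_xt_x^2\big).
\]
By \eqref{eq:small}, $\E[|L|^me^{|L|}]\le C_mN^{-am/2}$. So we may replace $e^{-L}$ by its Taylor polynomial of a large fixed order, which has bounded $L^2$ norm. Next, Bonferroni's inequalities give
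\[
 \Big|\prod_{x\in S}(1-j_x\xi_x)-\sum_{K\subset S,\,|K|<n}(-1)^{|K|}j_K\xi_K\Big|
 \le\sum_{K\subset S,\,|K|=n}\xi_K .
\]
By the Cauchy--Schwarz inequality, \eqref{eq:tail} and \eqref{eq:dilute}, this second replacement costs at most $C\sum_{K\subset S,|K|=n}N^{-a\kappa(K)/4}$.

To bound this sum, choose $R=R(n)$ so that $g(x,y)\le g_0/n$ when $|x-y|\ge R$. Let $i$ be the largest size of an $R$-separated subset of $K$. There are at most $C_n|S|^i$ sets $K$ with a given $i$. By \eqref{eq:kappa} and monotonicity, they satisfy both $\kappa(K)\ge i/2$ and $\kappa(K)\ge cn^{1-2/d}$. The sum is therefore at most
\[
 C_n\sum_{i\le n}|S|^iN^{-ai/16}N^{-can^{1-2/d}/8}\le C_n'N^{-can^{1-2/d}/8},
\]
which is $O(N^{-M})$ when $n$ is large.

\smallskip\noindent\emph{Taylor expansion.}
We are left with $N^{O(1)}$ terms. Each is a polynomial of bounded degree in $J$, with bounded coefficients, multiplied by a function $\E[t_{x_1}\cdots t_{x_l}\xi_K]$ with $l$ and $|K|$ bounded. This function depends on boundedly many coordinates of $\psi$. It is the convolution of a function of polynomial growth with a Gaussian density whose covariance lies between $\frac12I$ and $CI$. Its derivatives of any fixed order are thus bounded on $[-1,1]^A$. On $[-2r,2r]^A$ it differs from its Taylor polynomial of order $m$ by $O(r^m)$, so it is tame.
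\end{proof}

\subsection{The gradient of the effective potential}

We next show that $\nabla W$ is close to the linear map $\psi\mapsto V\psi$. Put $R_x=\partial_xW-V_x\psi_x$, and let $A_x=\{y\in A:|y-x|_\infty<T\}$.

\begin{lemma}\label{lem:grad}
For $\|\psi\|_\infty\le r$ and $x\in A$,
\[
 |R_x|\le N^{o(1)}r^2V_x+N^{-\tau a}\sum_{y\in A_x}V_y+e^{-c(\log N)^2}.
\]
\end{lemma}

\begin{proof}
\emph{The influence of the other sites.} Define
\[
 \chi(t)=\frac{\E\big[\prod_{y\ne x}\omega_y(\zeta_y+\psi_y)\,\big|\,\zeta_x=t\big]}
 {\E\prod_{y\ne x}\omega_y(\zeta_y+\psi_y)},\qquad \underline b=\min_{y\in A_x}b_y .
\]
Given $\zeta_x=t$, the field is Gaussian, its covariance vanishes at $\ell^\infty$ distance $2T$ or more, and its law off $A_x$ is unchanged. If $|t|\le(1+2\tau)\underline b$, then by \eqref{eq:Gamma} the conditional mean of $\zeta_y+\psi_y$ is at most $(1-4\tau)(1+2\tau)b_y+r\le(1-\tau)b_y$ in absolute value, for every $y\ne x$. So Lemma~\ref{lem:block} and \eqref{eq:KP} apply to both the numerator and the denominator. The two sets of activities agree, except for polymers containing one of the at most $3^d$ blocks that meet $A_x$. Hence
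\begin{equation}\label{eq:chi}
 \chi(t)=1+O(r^2)\quad\text{for }|t|\le(1+2\tau)\underline b,\qquad
 \chi(t)\le e^{Cr^2(1+|t|)}\quad\text{for all }t.
\end{equation}
The second bound follows from the first because $\chi$ is log-concave, by Pr\'ekopa's theorem.

As a function of $\psi_x$ alone, $e^{-W}$ is proportional to
\[
 \int_\R\omega_x(t+\psi_x)\chi(t)\phi_{\Gamma_0}(t)\dd t,
\]
and this integral is $1+O(r^2)$ by \eqref{eq:chi}, \eqref{eq:small} and \eqref{eq:dilute}. We now differentiate it.

\smallskip\noindent\emph{Sites outside $J$.} Here $R_x$ is $V_x$ times the mean of $t$ under the normalized integrand. By the same three estimates this mean is $O(r^2)$.

\smallskip\noindent\emph{Sites in $J$.} With $t_*=-b_x-\psi_x$ we get
\[
 \partial_xW=\rho_x-(1+O(r^2))\chi(t_*)\phi_{\Gamma_0}(t_*).
\]
If $b_x>\log N$, then both terms, and also $V_x$, are at most $e^{-c(\log N)^2}$. Suppose that $b_x\le\log N$. Since $\Gamma_0=g_0-r^3$, \eqref{eq:w} gives
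\[
 \phi_{\Gamma_0}(t_*)=\phi_{g_0}(b_x)\Big(1-\frac{b_x\psi_x}{g_0}+O(N^{o(1)}r^2)\Big)
 =\rho_x-V_x\psi_x+O(N^{o(1)}r^2V_x).
\]
If $b_x\le(1+\tau)\underline b$, then $\chi(t_*)=1+O(r^2)$, and so $|R_x|\le N^{o(1)}r^2V_x$. Otherwise $b_x>(1+\tau)b_y$ for some $y\in A_x$, which implies $V_x\le N^{-2\tau a+o(1)}V_y$. Since $\chi(t_*)\le2$ by \eqref{eq:chi}, we then have $|R_x|\le CV_x\le N^{-\tau a}V_y$.
\end{proof}

Together with \eqref{eq:hess} and $|W(J,0)|\le C|A|$, the lemma gives the global bound
\begin{equation}\label{eq:growth}
 |W(J,\psi)|+\|R(J,\psi)\|_\infty\le N^C(1+\|\psi\|_\infty)^2\qquad(\psi\in\R^A).
\end{equation}

\section{The long-range field}\label{sec:long}

For $s\in[0,1]$ and $J\subset A$, let $\mu_s$ be the probability measure on $\R^A$ with density proportional to $e^{-sW(J,\psi)}$ with respect to the centered Gaussian law of covariance $\Lambda$. Differentiating its normalizing constant in $s$ gives
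\begin{equation}\label{eq:interp}
 \log Z(J)=-\int_0^1\mu_s(W)\dd s .
\end{equation}
Put $\Lambda^{(s)}=(\Lambda^{-1}+sV)^{-1}$, which is at most $\Lambda$ as a quadratic form, and $\fd=s\Lambda^{(s)}R$. For smooth $F$ of polynomial growth together with its gradient, integration by parts gives
\begin{equation}\label{eq:ibp}
 \mu_s(\psi_xF)=\mu_s\Big(\sum_y\Lambda^{(s)}(x,y)\partial_yF-\fd_xF\Big).
\end{equation}
The entries of $\Lambda^{(s)}$ are bounded by $\Lambda_0$. By Proposition~\ref{prop:Wtame}, the functions $\fd_x$ are therefore tame, uniformly in $x$ and $s$.

\subsection{Confinement}

\begin{lemma}\label{lem:confine}
Uniformly in $s$ and $J$, we have $\|\fd\|_\infty\le N^{o(1)}r^2$ for $\psi\in[-r,r]^A$. Moreover, for each fixed $n$, the quantity $\mu_s\big((1+\|\psi\|_\infty)^n;\ \|\psi\|_\infty>r\big)$ is negligible.
\end{lemma}

\begin{proof}
Let $\mathsf S=(I+sgV)^{-1}$. Then $I+s\Lambda V=\mathsf S^{-1}(I-s\mathsf S\Gamma V)$, and so
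\[
 \Lambda^{(s)}=(I-s\mathsf S\Gamma V)^{-1}(g_{sV}-\mathsf S\Gamma).
\]
By \eqref{eq:killing}, \eqref{eq:small} and \eqref{eq:Gamma}, the first factor has norm at most two. Thus
\[
 \|\fd\|_\infty\le2\|sg_{sV}R\|_\infty+2T\|R\|_\infty .
\]
Lemma~\ref{lem:grad} bounds the last term by $T^{d+1}N^{-a+o(1)}\le r^2$. If $y\in A_x$, a walk from $y$ hits $x$ within $T^2$ steps with probability at least $cT^{-d}$. Along any such path, killing at the rates given by $sV$ has probability $o(1)$. Hence $g_{sV}(z,x)\le CT^dg_{sV}(z,y)$ for all $z$. Lemma~\ref{lem:grad} and \eqref{eq:killing} now give
\[
 \|sg_{sV}R\|_\infty\le N^{o(1)}r^2+CT^{2d}N^{-\tau a}+g_0|A|e^{-c(\log N)^2}\le N^{o(1)}r^2 .
\]
This is the first claim.

Let $\overline\psi(s)$ be the mean vector of $\mu_s$, and suppose that $\|\overline\psi(s)\|_\infty\le r/2$. By \eqref{eq:BL},
\[
 \mu_s(\|\psi\|_\infty>t)\le2|A|e^{-t^2/(8r^3)}\qquad(t\ge r),
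\]
which implies the second claim for this $s$. Taking $F=1$ in \eqref{eq:ibp} gives $\overline\psi(s)=-\mu_s(\fd)$. By the first claim and \eqref{eq:growth}, it follows that $\|\overline\psi(s)\|_\infty\le N^{o(1)}r^2<r/4$. The function $\overline\psi$ is continuous and $\overline\psi(0)=0$. So its norm never reaches $r/2$, and the second claim holds for all $s$.
\end{proof}

\subsection{Iterated integration by parts}

\begin{proposition}\label{prop:Ztame}
The function $J\mapsto\log Z(J)$ is tame.
\end{proposition}

\begin{proof}
Let $F(J,\psi)$ be a polynomial of degree at most $n$, and let $\|F\|$ be its supremum norm on $\{0,1\}^A\times[-r,r]^A$. For $\psi,v\in\R^A$ and $l=0,1,2$, its derivatives in the direction $v$ satisfy
\begin{equation}\label{eq:markov}
 |\partial_v^lF(J,\psi)|\le C_n\|F\|\Big(\frac{\|v\|_\infty}r\Big)^l\Big(1+\frac{\|\psi\|_\infty}r\Big)^n .
\end{equation}
To see this, rescale $\psi$ and $v$ to vectors $\psi',v'$ of norm $r$. The polynomial $(t_1,t_2)\mapsto F(J,t_1\psi'+t_2v')$ is bounded by $\|F\|$ on $|t_1|+|t_2|\le1$, so its coefficients are at most $C_n\|F\|$ in absolute value.

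We claim that for all integers $i,n\ge0$ there are $k$ and $C$ such that
\begin{equation}\label{eq:claim}
 \dist_k\big(J\mapsto\mu_s(F)\big)\le Cr^{i/2}\|F\|
\end{equation}
for all large $N$, all $s$, and all $F$ of degree at most $n$. We use induction on $i$, for all $n$ at once. The case $i=0$ follows from \eqref{eq:markov} and Lemma~\ref{lem:confine}.

For the induction step, write $F(J,\psi)=F(J,0)+\sum_x\psi_x\int_0^1(\partial_xF)(J,t\psi)\dd t$ and apply \eqref{eq:ibp}. This gives
\[
 \mu_s(F)=F(J,0)+\mu_s(\cT F),
\]
where
\[
 \cT F(J,\psi)=\int_0^1\Big(t\Tr\big(\Lambda^{(s)}\nabla^2F\big)(J,t\psi)
 -\big\langle\fd(J,\psi),\nabla F(J,t\psi)\big\rangle\Big)\dd t .
\]
Replace each $\fd_x$ by a polynomial of bounded degree that is within $r^{i+2}$ of it on $\{0,1\}^A\times[-r,r]^A$. This turns $\cT F$ into a polynomial $F'$ whose degree is bounded in terms of $i$ and $n$. By \eqref{eq:markov}, \eqref{eq:growth} and Lemma~\ref{lem:confine},
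\[
 |\mu_s(\cT F)-\mu_s(F')|\le Cr^{i+1}\|F\| .
\]
The trace is the expectation of $\partial_v^2F$ for a centered Gaussian vector $v$ with covariance $\Lambda^{(s)}$, and $\E\|v\|_\infty^2\le Cr^3\log N$. Hence \eqref{eq:markov} and Lemma~\ref{lem:confine} give
\[
 \|F'\|\le C\big(r\log N+N^{o(1)}r\big)\|F\|\le r^{1/2}\|F\| .
\]
Since $F(J,0)$ is a polynomial of degree at most $n$, the induction hypothesis for $F'$ proves \eqref{eq:claim} with $i+1$ in place of $i$.

By Proposition~\ref{prop:Wtame}, $W$ is within $O(N^{-M})$ on the cube of a polynomial $F$ of bounded degree with $\|F\|\le N^C$. Lemma~\ref{lem:confine}, \eqref{eq:growth} and \eqref{eq:markov} show that $\mu_s(W)=\mu_s(F)+O(N^{-M})$. Taking $i$ large in \eqref{eq:claim}, we see that $\mu_s(W)$ is tame uniformly in $s$. The proposition follows from \eqref{eq:interp}.
\end{proof}

\section{Proof of the expansion}\label{sec:proof}

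\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:profile}(i) and (ii), it suffices to treat pairs satisfying \eqref{eq:dilute}. Since $u=g\rho$, the Cameron--Martin formula gives
\[
 \Pp(\Omega)=e^{-\cE(u,u)/2}\,\E\prod_{x\in A}\one_{\{\varphi_x\ge-b_x\}}e^{-\rho_x\varphi_x}
 =e^{-\cF}\,\E\Big[e^{-\frac12\sum_xV_x(\varphi_x^2-g_0)}\prod_{x\in A}Y_x\Big].
\]
The exponential in the last expectation has mean $\dettwo(I+gV)^{-1/2}$, and after normalization it is the density of $\Q$ with respect to $\Pp$. Hence
\[
 \Pp(\Omega)=\dettwo(I+gV)^{-1/2}e^{-\cF+\Phi(A)} .
\]
Comparing \eqref{eq:Y} with \eqref{eq:Z}, we also have
\[
 \Phi(J)=\log Z(J)-\log Z(\varnothing)+\sum_{x\in A}j_x\big(w(b_x)-\tfrac12g_0V_x\big).
\]
So $\Phi$ is tame by Proposition~\ref{prop:Ztame}. Since $\widehat\Phi=U$, Lemma~\ref{lem:sym} gives \eqref{eq:main}.
\end{proof}

\section{The size of the corrections}\label{sec:size}

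In this section $A=D_N$ and $h\ge-H_N$ is constant. If $h>\log N$, then $\log\Pp(\Omega)$, $\cF$, $\log\dettwo(I+gV)$ and the sums in Theorem~\ref{thm:size} are all negligible, since $b\ge h$. So we assume $h\le\log N$. Put $\nu=\min\{d-2,2\}$. For $x,y\in A$ we have
\begin{gather}
 \sqrt{(4-o(1))g_0\log N}\le b_x\le2\log N,\qquad w(b_x)+\rho_x+V_x\le N^{-2+o(1)},\label{eq:b}\\
 |b_x-b_y|\le N^{-1+o(1)}|x-y|,\qquad 0\le g(x,y)-g_V(x,y)\le N^{-\nu+o(1)}.\label{eq:slow}
\end{gather}
The first line is Lemma~\ref{lem:profile} with \eqref{eq:w}. The second follows from the first, using \eqref{eq:green}, $u=g\rho$ and the entrywise bound $g-g_V\le gVg$.

Let $\theta(m)=m(1-\alpha)/(1+m\alpha)$, so that $\gamma_m=d-2-2\theta(m)$. By concavity, both $\theta$ and $s\mapsto1+\theta(s-1)=s/(1+(s-1)\alpha)$ are subadditive. By \eqref{eq:kappa}, $\kappa(K)\ge1+\theta(|K|-1)$. Finally,
\begin{equation}\label{eq:nu}
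 2\theta(1)<\nu\le d-2 .
\end{equation}
This is clear for $d\ge4$, and for $d=3$ it is the inequality $\alpha>1/3$.

\subsection{Moments}

For a nonempty set $S\subset A$ of bounded size put $\fm(S)=\E^{\Q}\prod_{x\in S}(Y_x-1)$. Expanding the logarithm in \eqref{eq:U} gives
\begin{equation}\label{eq:Useries}
 U(K)=\sum_{l\ge1}\frac{(-1)^{l-1}}l\sum_{S_1\cup\dots\cup S_l=K}\fm(S_1)\cdots\fm(S_l).
\end{equation}
By a \emph{shift derivative} of $\fm(S)$ we mean a derivative at zero with respect to the mean of the Gaussian vector $(\varphi_x)_{x\in S}$, the functions $Y_x$ being held fixed. Order zero is allowed.

\begin{lemma}\label{lem:moments}
Every shift derivative of $\fm(S)$ of fixed order is $O(N^{-2\kappa(S)+o(1)})$. The shift derivatives of $\fm(\{x\})$ of order at most two are $O(N^{-2-\nu+o(1)})$, and $\fm(\{x\})=O(N^{-4+o(1)})$.
\end{lemma}

\begin{proof}
The restriction of $g_V$ to $S$ has eigenvalues in $[1/3,g_0|S|]$. A shift derivative therefore multiplies the integrand by a polynomial with bounded coefficients. The region where some $|\varphi_x|$ exceeds $(\log N)^2$ contributes negligibly. Elsewhere the polynomial is $O(N^{o(1)})$ and, with $\xi_x=\one_{\{\varphi_x<-b_x\}}$,
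\begin{equation}\label{eq:Yapprox}
 q_x=O(N^{-2+o(1)}),\qquad Y_x-1=q_x-\xi_x+O\big(N^{-2+o(1)}(\xi_x+N^{-2})\big).
\end{equation}
The first claim now follows from \eqref{eq:tail}, \eqref{eq:b} and the inequality $\kappa(S')+|S\setminus S'|\ge\kappa(S)$ for $S'\subset S$.

For $S=\{x\}$, the error term in \eqref{eq:Yapprox} contributes $O(N^{-4+o(1)})$. If $\varphi_x$ has mean $z$ and variance $v$, the expectation of $q_x-\xi_x$ is
\[
 w(b_x)+w'(b_x)z+\tfrac12w''(b_x)(z^2+v-g_0)-p\big((b_x+z)\sqrt{g_0/v}\big).
\]
At $(z,v)=(0,g_0)$, its derivative of order $i\le2$ in $z$ is $(w-p)^{(i)}(b_x)$, and its first derivative in $v$ is $\frac12(w-p)''(b_x)$. These are $O(N^{-4+o(1)})$. For $z=0$ and $g_V(x,x)\le v\le g_0$, all its derivatives of fixed order are $O(N^{-2+o(1)})$. Taylor's formula in $v$ and \eqref{eq:slow} give the remaining two claims, because $1\le\nu\le2$.
\end{proof}

\subsection{Power counting}

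The next lemma is the usual decomposition into sectors \cite{Hepp}.

\begin{lemma}\label{lem:hepp}
Let $H$ be a fixed multigraph on $\{1,\dots,l\}$. For a partition $\cP$ of the vertices, let $e(\cP)$ be the number of edges joining different parts. Then
\[
 \sum_{x_1,\dots,x_l\in D_N}\ \prod_{ij\in H}(1+|x_i-x_j|)^{2-d}
 \le N^{o(1)}\max_{\cP}N^{d|\cP|-(d-2)e(\cP)} .
\]
\end{lemma}

\begin{proof}
Let $m_0$ be the least integer with $2^{m_0}>\operatorname{diam}D_N$. For $0\le m<m_0$, let $\cP_m$ be the partition into connected components for the relation $|x_i-x_j|<2^m$. There are $O((\log N)^l)$ possible sequences $(\cP_m)$. Fix one. Placing the points along a minimal spanning tree shows that the number of configurations is at most
\[
 CN^d\prod_m2^{d(|\cP_m|-1)}\le C\prod_m2^{d|\cP_m|}.
\]
An edge joining different parts of $\cP_m$ has length at least $2^m$, so the summand is at most $C\prod_m2^{-(d-2)e(\cP_m)}$. Multiply the two bounds and use $2^{m_0}\asymp N$.
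\end{proof}

\begin{proposition}\label{prop:power}
For fixed $n\ge3$ and $m=\lceil(n+2)/3\rceil$,
\[
 \sum_{|K|=n}|U(K)|\le N^{\gamma_m+o(1)} .
\]
For fixed $\eps>0$, the sum of $|U(\{x,y\})|$ over $|x-y|>N^\eps$ is at most $N^{\max\{d-4,\gamma_2\}+o(1)}$.
\end{proposition}

\begin{proof}
\emph{Expansion in graphs.} Let $|K|=n\ge2$. Split $K$ into \emph{groups} $K_1,\dots,K_l$, the connected components for the relation $|x-y|\le N^\eps$. Regard $U(K)$ as a function of the entries of the covariance matrix on $K$ that join different groups. Their actual values are $O(N^{-\eps})$. For entries of this size, the moments $\fm(S)$ and their derivatives of any fixed order are $O(N^{-c})$, by H\"older's inequality. So \eqref{eq:Useries} can be differentiated term by term and truncated to any precision $N^{-M}$. Moreover $U(K)$ equals its Taylor polynomial at zero in these entries, of a large fixed order, up to $O(N^{-M})$. We take $M$ so large that the errors can be summed over $K$.

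The Taylor monomials correspond to multigraphs whose edges join sites of different groups. Let $H$ be the induced multigraph on the groups. If $K$ splits into two nonempty independent parts, then $\Phi$ is additive and $U(K)=0$. Hence the Taylor coefficient vanishes unless $H$ is connected.

The derivative of a Gaussian expectation in the covariance entry $(x,y)$ equals its mixed shift derivative at $x$ and $y$. When the entries between groups vanish, $\fm(S)$ and its shift derivatives factorize over the groups. By \eqref{eq:Useries}, Lemma~\ref{lem:moments} and subadditivity of $\kappa$, the coefficient is thus at most
\begin{equation}\label{eq:weight}
 N^{-\nu n'+o(1)}\prod_{i=1}^lN^{-2-2\theta(|K_i|-1)}
\end{equation}
in absolute value, where $n'$ is the number of one-site groups of degree at most two in $H$.

\smallskip\noindent\emph{Summation over positions.}
Pick $x_i\in K_i$. For $x\in K_i$ and $y\in K_j$ with $i\ne j$, we have $g_V(x,y)\le C_n(1+|x_i-x_j|)^{2-d}$. Given the points $x_i$, there are at most $CN^{\eps d(n-l)}$ choices of $K$. Apply Lemma~\ref{lem:hepp} and fix a partition $\cP$ of the groups.

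Contracting the parts of $\cP$ and deleting loops gives a connected multigraph with $\ell=e(\cP)-|\cP|+1\ge0$ independent cycles. Let $s_1,s_2,\dots$ be the numbers of sites in the parts that have at least two sites. Among the one-site parts, let $n_2$ have degree at most two and $n_3$ have degree at least three. Note that $n_2\le n'$. By \eqref{eq:weight} and subadditivity, and apart from the factor $N^{\eps d(n-l)+o(1)}$, the exponent of $N$ is at most
\[
 d-2-(d-2)\ell-\nu n_2-2\sum_i\theta(s_i-1).
\]
By \eqref{eq:nu} and subadditivity of $\theta$, this is at most $\gamma_{m'}$ with $m'=\ell+n_2+\sum_i(s_i-1)$.

If $|\cP|=1$, then $m'=n-1$, which is at least $(n+2)/3$ for $n\ge3$. If $|\cP|\ge2$, then all degrees are positive and the sum of $\deg-2$ over the parts equals $2\ell-2$. So $n_3$ is at most $2\ell-2$ plus the number of leaves, and
\[
 n=n_3+n_2+\sum_is_i\le2\ell-2+2n_2+\sum_i(s_i+1)\le3m'-2 .
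\]
In both cases $m'\ge m$. As $\gamma_m$ is decreasing in $m$ and $\eps$ is arbitrary, the first claim follows.

For the second claim $n=l=2$. The partition into two parts has $m'\ge2$ by the last display. The partition with one part contributes $N^{d-4+o(1)}$ by \eqref{eq:weight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
(i) Apply Theorem~\ref{thm:main} with a large $M$ and an order $k'\ge\max\{k,k_0\}$. Then discard the sets with $k<|K|\le k'$ by Proposition~\ref{prop:power}.

(ii) Start from (i) with $k=2$. Singletons contribute $O(N^{d-4+o(1)})$ by Lemma~\ref{lem:moments}, and pairs at distance more than $N^\eps$ are covered by Proposition~\ref{prop:power}. For the other pairs, Lemma~\ref{lem:moments} and \eqref{eq:Yapprox} give
\[
 U(\{x,y\})=\Q(\varphi_x<-b_x,\ \varphi_y<-b_y)+O(N^{-4+o(1)}).
\]
If $x$ and $y$ are not neighbours, \eqref{eq:tail} bounds this probability by $N^{-4/(1+\alpha')+o(1)}$, where $\alpha'=\max_{|z|>1}g(0,z)/g_0$. We have $\alpha'<\alpha$, since a walk from such a $z$ avoids the neighbours of the origin with positive probability.

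If $x$ and $y$ are neighbours, compare Gaussian densities on the square $[-(\log N)^2,(\log N)^2]^2$ using \eqref{eq:slow}. Up to a negligible term, the probability is $(1+O(N^{-1+o(1)}))p_2(b_x)$, and $p_2(b_x)\le N^{-4/(1+\alpha)+o(1)}$. All but $O(N^{d-1})$ sites of $D_N$ have $2d$ neighbours in $D_N$. So the neighbouring pairs contribute $d\sum_xp_2(b_x)+O(N^{\gamma_1-1+o(1)})$. As $\eps$ is arbitrary, \eqref{eq:pairs} holds for any
\begin{equation}\label{eq:gammaprime}
 \gamma'>\max\Big\{d-4,\ \gamma_2,\ \gamma_1-1,\ d-\frac4{1+\alpha'}\Big\},
\end{equation}
and this maximum is less than $\gamma_1$.

Let $d=3$. By the maximum principle, $\alpha'$ is attained at $e_1+e_2$ or at $2e_1$. Reflection in the plane $x_1-x_2=1$ shows that $g(0,2e_1)\le g(0,e_1+e_2)$. Harmonicity at $e_1$ then gives $6\alpha\ge1+4\alpha'$, so $\alpha'<0.261$. The maximum in \eqref{eq:gammaprime} is therefore less than $-1/6$.
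\end{proof}

\section{The critical window}\label{sec:window}

Now $h$ is given by \eqref{eq:window}. By \eqref{eq:w} and Mills' ratio, uniformly for bounded $t$,
\begin{equation}\label{eq:wwindow}
 \frac{h^2}{g_0^2}\,w\Big(h+\frac{g_0t}h\Big)\sim-\frac h{g_0}\,w'\Big(h+\frac{g_0t}h\Big)
 \sim w''\Big(h+\frac{g_0t}h\Big)\sim\frac{2e^{-\beta-t}}{\sqrt{2\pi}\,g_0N^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:window}(i)]
Take $v=(g_0/h)f_\beta(\cdot/N)$ in \eqref{eq:stable}. By \eqref{eq:wwindow}, \eqref{eq:green}, \eqref{eq:fbeta} and convergence of Riemann sums, the right side is $o(1/h)$. Hence, uniformly on $D_N$,
\begin{equation}\label{eq:conv}
 \frac h{g_0}u_x=f_\beta(x/N)+o(1),\qquad 2dN^2V_x=\mathsf V_\beta(x/N)+o(1).
\end{equation}
Insert this into $\cF=\sum_x(\frac12\rho_xu_x+w(b_x))$ and use $\int\mathsf V_\beta f_\beta=\int|\nabla f_\beta|^2$. The result is $\cF\sim\mathcal C(\beta)N^{d-2}/\log N$.

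The eigenvalues of $gV$ are nonnegative, so
\[
 |\log\dettwo(I+gV)|\le\tfrac12\Tr\big((gV)^2\big)\le N^{d-2-\nu+o(1)}.
\]
By \eqref{eq:nu}, this is smaller than $N^{\gamma_1}$ by a power of $N$. Laplace's method at the corner of the quadrant gives
\[
 p_2(t)\sim\frac{(1+\alpha)^{3/2}}{2\pi(1-\alpha)^{1/2}}\,\frac{g_0}{t^2}\,
 e^{-t^2/(g_0(1+\alpha))}\qquad(t\to\infty).
\]
By \eqref{eq:conv}, $b_x^2/g_0=4\log N+\log\log N+2\beta+2f_\beta(x/N)+o(1)$. Thus $d\sum_xp_2(b_x)$ is asymptotic to the expression in the theorem, and \eqref{eq:pairs} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}(ii)]
We pass to the continuum in each term of \eqref{eq:pairs}, whose error is now $O(N^{-1/6})$.

\smallskip\noindent\emph{The determinant.}
Let $Q_x=x/N+[0,1/N)^3$. Consider the operator on $L^2(\R^3)$ whose kernel equals $N^3\sqrt{V_xV_y}\,g(x,y)$ on $Q_x\times Q_y$. It has the same nonzero eigenvalues as $gV$. Its kernel is supported in a fixed bounded set and is at most $C/|x'-y'|$ at $(x',y')$. By \eqref{eq:conv} and \eqref{eq:green}, it converges almost everywhere to the kernel of $\mathsf K_\beta$. Dominated convergence gives convergence in Hilbert--Schmidt norm, and $\dettwo$ is continuous in this norm \cite[Theorem~9.2]{Simon}.

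\smallskip\noindent\emph{The profile.}
Since $w$ is positive, convex and decreasing, the direct method gives a unique minimizer $v_N\ge0$, as in \cite[Proposition~0.2]{LS}. Put $\bar v=v_N(\cdot/N)$ and $\bar\rho=-w'(h+\bar v)$ on $\R^3$. The Euler--Lagrange equation reads
\[
 \bar v(x)=\int_{ND}\frac{3\bar\rho(y)}{2\pi|x-y|}\dd y .
\]
From \eqref{eq:wwindow} we obtain in turn
\[
 \bar\rho\le\frac C{N^2h},\qquad \bar v\le\frac Ch,\qquad
 |\nabla\bar v|\le\frac C{Nh},\qquad|\nabla\bar\rho|\le\frac C{N^3h}.
\]
For $x\in D_N$, compare the integral with $\sum_{y\in D_N}g(x,y)\bar\rho(y)$, one unit cube at a time. By \eqref{eq:green}, the difference is at most
\[
 \frac C{N^2h}\Big[\sum_{y\in D_N}\Big(\frac1{(1+|x-y|)^2}+\frac1{N(1+|x-y|)}\Big)
 +\sum_{y\in\partial_N}\frac1{1+|x-y|}\Big],
\]
where $\partial_N$ is the set of sites within distance two of the boundary of $ND$. As the boundary is Lipschitz, $\partial_N$ has $O(R^2)$ points in any ball of radius $R\ge1$. The bracket is therefore $O(N)$, and \eqref{eq:stable} gives
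\begin{equation}\label{eq:ubar}
 \max_{x\in D_N}|u_x-\bar v(x)|\le\frac C{Nh}.
\end{equation}

\smallskip\noindent\emph{The exponent.}
Put $L(t)=w(h+t)-\frac12tw'(h+t)$. The two Euler--Lagrange equations give $\cF=\sum_{x\in D_N}L(u_x)$ and $\overline{\cF}_N=\int_{ND}L(\bar v)\dd x$. For $0\le t\le C/h$ we have $|L(t)|\le C/(Nh)^2$ and $|L'(t)|\le C/(N^2h)$. Using \eqref{eq:ubar} and the bound on $\nabla\bar v$, and treating the $O(N^2)$ boundary cubes separately, we get
\[
 |\cF-\overline{\cF}_N|\le CN^3\cdot\frac1{N^2h}\cdot\frac1{Nh}+\frac{CN^2}{(Nh)^2}
 =O\Big(\frac1{\log N}\Big).
\]
On the same range, $p_2(h+t)$ and its derivative are $O(N^{-4/(1+\alpha)+o(1)})$. The same comparison thus gives
\[
 \sum_{x\in D_N}p_2(b_x)=N^3\int_Dp_2(h+v_N)\dd x+O(N^{\gamma_1-1+o(1)}).
\]
Since $\gamma_1<1$, all the errors tend to zero.
\end{proof}

\end{document}
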